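# Euler systems without big image, and the equivariant Tamagawa number conjecture over imaginary quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an Euler system of core rank one gives the full integral divisibility in the cyclotomic main conjecture as soon as the residual representation is absolutely irreducible. No element with rank one coinvariants is needed, and the trivial and cyclotomic residual characters are allowed. We deduce the equivariant Tamagawa number conjecture at $s=0$ for every abelian extension of every imaginary quadratic field. We also deduce Kato's divisibility for modular forms at every odd residually irreducible prime.

## 1. Introduction

### Elliptic units and class groups

Let $k$ be an imaginary quadratic field. Chapdelaine and Kučera [CK] use roots of elliptic units to construct annihilators of the $p$-class groups of certain cyclic $p$-extensions of $k$, for odd $p\nmid h_k$.

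The underlying problem is to find the exact relation between elliptic units and class groups, as $\mathbb Z[G]$-modules, for an arbitrary abelian extension $K/k$ with group $G$. The conjectural answer is the equivariant Tamagawa number conjecture (eTNC) for $(h^0(\operatorname{Spec}K),\mathbb Z[G])$, recalled in §7.

Over $\mathbb Q$ the conjecture is a theorem of Burns–Greither [BG] and Flach [Fl]. Over $k$ its $p$-part was proved:

- by Bley [Bl] for split $p\nmid h_k$;
- by Bullach–Hofer [BH] for all split $p$, and for non-split $p$ under a $\mu=0$ hypothesis;
- by Bullach–Burns [BB] for all $p>3$.

The non-split primes $2$ and $3$ remained open. We prove the whole conjecture, by an argument that treats all primes alike and does not use these three results.

**Theorem A.** *The eTNC for $(h^0(\operatorname{Spec}K),\mathbb Z[\operatorname{Gal}(K/k)])$ holds for every finite abelian extension $K$ of every imaginary quadratic field $k$.*

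By known implications [Bu, BKS], the Rubin–Stark conjecture, the Mazur–Rubin–Sano conjecture and Chinburg's $\Omega(3)$-conjecture follow for all these extensions, with no prime inverted. Corollary 7.1 gives the consequence for annihilators of class groups.

### Euler systems

Theorem A rests on a general result. Let $k$ be any number field and $T$ a $p$-adic representation of $G_k$. The general Euler system bounds of Kato, Perrin-Riou, Rubin, Mazur–Rubin and Kings–Loeffler–Zerbes [Ka1, PR, Ru, MR, KLZ] require a "big image" hypothesis, whose essential part is:

$(\tau)$ there is $\tau\in G_{k(\mu_{p^\infty})}$ such that $T/(\tau-1)T$ is free of rank one.

Bounds up to powers of $p$ require the rational version of $(\tau)$.

The hypothesis fails for an elliptic curve whose mod $p$ image has order prime to $p$. It fails at every $p$, even rationally, for the tensor product of the Tate modules of two elliptic curves, since elements of $SO_4$ have fixed spaces of even dimension. We remove it. The terms in the next statement are defined in §2.

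**Theorem B.** *Let $k$ be a number field and $p$ a prime, with $k$ totally imaginary if $p=2$. Let $T$ be a representation of $G_k$ over the integers of a $p$-adic field, with Greenberg local conditions of core rank one. Let $H^1,H^2$ be the cohomology groups of its Selmer complex over the cyclotomic Iwasawa algebra $\Lambda$. Suppose that the residual representation is absolutely irreducible.*

*If $c$ is an Euler system whose bottom class $c_k\in H^1$ is not torsion, then $H^2$ is torsion, $H^1$ has rank one, and*
$$\operatorname{char}_\Lambda(H^2)\ \text{ divides }\ \operatorname{char}_\Lambda(H^1/\Lambda c_k)\quad\text{in }\Lambda .$$

**Corollary C.** *Let $f$ be a newform of weight at least $2$ and $p$ an odd prime. Let $T$ be a stable lattice in a $p$-adic representation attached to $f$, with irreducible reduction. Then, in the notation of [Ka2, §12], for every height one prime $\mathfrak p$,*
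$$\operatorname{length}\mathbf H^2(T)_{\mathfrak p}\le \operatorname{length}\bigl(\mathbf H^1(T)_{\mathfrak p}/Z(f,T)_{\mathfrak p}\bigr).$$

This is one inequality in Kato's main conjecture [Ka2, Conj. 12.10]. At primes $\mathfrak p\ni p$, Kato's Theorem 12.5 assumes that the image contains $SL_2(\mathbb Z_p)$, as does the application to elliptic curves in [BB]. Hypothesis $(\tau)$ is still assumed in recent integral main conjectures [BCS, Xu].

### Method

We use no Kolyvagin derivatives. Locally the Selmer complex is a $d\times(d+1)$ matrix, and we must show that $c_k$ is a multiple of its vector of maximal minors.

We show that twisting by tamely ramified characters deforms this matrix into the *generic* matrix (§4). The kernel of the generic matrix is generated by its vector of minors, so a class that survives all such deformations is a multiple of that vector (§3).

This works directly at the prime above $p$, even with group ring coefficients. At the other primes it works for sufficiently ramified twists of $T$ (§5). A congruence argument then recovers $T$ from its twists (§6).

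Several ideas come from earlier work. The determinantal viewpoint, and the use of tame extensions to get past trivial zeros, follow [BKS, BBDS]. The Bockstein maps of §4 are tame analogues of Nekovář's height pairings [Ne]. The limit argument in §5 is Taylor–Wiles patching [TW]. Gras [Gr] proposed replacing Kolyvagin's argument by conjectural capitulation in auxiliary cyclic extensions, which is similar in spirit.

## 2. Selmer complexes and Euler systems

### Definitions

Let $k$ and $p$ be as in Theorem B, and let $k_\infty/k$ be the cyclotomic $\mathbb Z_p$-extension, with group $\Gamma$. Let $R$ be a local reduced ring that is finite and free over $\mathbb Z_p$, with maximal ideal $\mathfrak m_R$ and residue field $\mathbb F$. Put $\Lambda=R[[\Gamma]]$ and $\mathfrak p_0=\mathfrak m_R\Lambda$.

Let $S$ be a finite set of places containing those above $p\infty$. Let $G_S=\operatorname{Gal}(k_S/k)$, where $k_S$ is the maximal extension unramified outside $S$. We write $G_v$, $I_v$ and $\mathrm{Fr}_v$ for decomposition groups, inertia groups and arithmetic Frobenius elements.

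Let $T$ be a finite free $R$-module with a continuous $G_S$-action. For each $v\mid p$ fix a $G_v$-stable $R$-direct summand $T_v^+\subset T$. The choice $T_v^+=T$ is allowed. We assume throughout:

- **(irr)** $\bar T=T\otimes_R\mathbb F$ is absolutely irreducible.
- **(rk)** The core rank $\sum_{v\mid p}[k_v:\mathbb Q_p]\operatorname{rk}T_v^+-\sum_{v\mid\infty}\operatorname{rk}T^{G_v}$ equals $1$.

Call a finite abelian $p$-extension $L/k$ *admissible* if it is unramified at $S$ and its Galois group $\Delta_L$ is generated by inertia groups. Then $L\cap k_S=k$. Let $Q_L$ be the set of primes ramified in $L$, and put $\Lambda_L=\Lambda[\Delta_L]$.

For a $\Lambda_L$-algebra $B$ put $T_B=T\otimes_RB$. An element $g\in G_k$ acts on it by $g\otimes[g]^{-1}$, where $[g]$ is the image of $g$ in $\Gamma\times\Delta_L$. Set
$$H_L=\ker\Bigl(H^1(G_{S\cup Q_L},T_{\Lambda_L})\to\bigoplus_{v\mid p}H^1\bigl(G_v,(T/T_v^+)_{\Lambda_L}\bigr)\Bigr).$$

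An *Euler system* is a family $c_L\in H_L$, indexed by the admissible $L$, such that for $L\subset L'$
$$\operatorname{cor}(c_{L'})=\Bigl(\prod_{q\in Q_{L'}\setminus Q_L}E_q\Bigr)c_L,\qquad E_q=\det\bigl(1-\mathrm{Fr}_q\mid T_{\Lambda_L}(-1)\bigr).$$

An Euler system remains one if we enlarge $S$ or extend scalars. For fixed $L$, the family $(c_{LL'})_{L'}$ is an Euler system for $T\otimes_R R[\Delta_L]$, with coefficient ring $R[\Delta_L]$ and set of places $S\cup Q_L$.

For a finite set $Q$ disjoint from $S$, with $T_B$ unramified outside $S\cup Q$, define using continuous cochains
$$C_Q(B)=\operatorname{Cone}\Bigl(C^\bullet(G_{S\cup Q},T_B)\oplus\bigoplus_vU_v\to\bigoplus_vC^\bullet(G_v,T_B)\Bigr)[-1].$$
Here $v$ runs over the finite places of $S$, and the local conditions are as follows.

- For $v\mid p$, take $U_v=C^\bullet(G_v,T_v^+\otimes B)$.
- For $v\nmid p$, if $R$ is a discrete valuation ring (DVR), take $U_v=C^\bullet(G_v/I_v,T^{I_v}\otimes B)$.
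- For $v\nmid p$, if $R$ is not a DVR, take $U_v=C^\bullet(G_v,T_B)$.

Put $C_L=C_{Q_L}(\Lambda_L)$. The groups in Theorem B are $H^i=H^i(C_k)$. If $R$ is a DVR and all $T_v^+=T$, they are the usual Iwasawa cohomology groups $\varprojlim_n H^i(\mathcal O_{k_n}[1/p],j_*T)$.

**Lemma 2.1.**

(a) *$C_L$ is perfect of amplitude $[0,2]$ and Euler characteristic $-1$, and its formation commutes with base change in $B$. Moreover $H^0(C_L)=0$ and $H^1(C_L)=H_L$. The localisation $C_{L,\mathfrak p_0}$ has amplitude $[1,2]$.*

(b) *Neither $H_L$ nor $C_{L,\mathfrak p_0}$ depends on $S$ or on the choice of local conditions at $v\nmid p$. If $R$ is a DVR, then $C_L$ is independent of $S$, and dropping the condition at a place $v\nmid p$ with $T^{I_v}=0$ does not change $C_L[1/p]$.*

(c) *The cone of the inflation map $\iota:C_k\to C_L\otimes^{\mathbf L}_{\Lambda_L}\Lambda$ is*
$$\bigoplus_{q\in Q_L}\bigl[T_\Lambda(-1)\xrightarrow{1-\mathrm{Fr}_q}T_\Lambda(-1)\bigr],$$
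*in degrees $1,2$. The element $E_L=\prod_{q\in Q_L}E_q\in\Lambda$ acts null-homotopically on this cone and is a unit at $\mathfrak p_0$.*

*Proof.* For $v\nmid p\infty$, local cohomology is computed by $\mathrm{Fr}_v-1$ acting on the modules
$$H^j(I_v,T_{\Lambda_L})=N_j\otimes\mathbb Z_p[[\Gamma]],\qquad j=0,1,$$
where $N_j$ is finitely generated over $\mathbb Z_p$. The image of $\mathrm{Fr}_v$ in $\Gamma$ is nontrivial, hence transcendental over $\mathbb F_p$ in $\mathbb F_p[[\Gamma]]$. So this operator is injective, and is bijective at $\mathfrak p_0$. If $T^{I_v}=0$, the $N_j$ are finite. Together with excision [Ne, §7.8], this gives (b) and (c).

The same facts give the description of $H^0$ and $H^1$, because $H^0(G_v,(T/T_v^+)_{\Lambda_L})=0$ for $v\mid p$.

Perfectness and base change are [FK, Prop. 1.6.5]. The Euler characteristic is $-1$ by Tate's formulas and (rk).

By Poitou–Tate duality, the dual of $H^3(C_L\otimes^{\mathbf L}\mathbb F)$ embeds in the space of $G_k$-maps $\bar T\to\mathbb F(1)$ that kill every $\bar T_v^+$. Some $T_v^+$ is nonzero by (rk), so this space is zero by (irr). This gives the amplitude of $C_L$.

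Finally, let $\kappa$ be the residue field of $\mathfrak p_0$. Some element of $G_k$ acts on $T_\kappa$ by a scalar different from $1$, so $H^0(G_k,T_\kappa)=0$. This gives the amplitude at $\mathfrak p_0$. ∎

### The determinantal element

Let $C$ be a complex over a field, with cohomology in degrees $1,2$ and Euler characteristic $-1$. Define $\Pi:\det^{-1}C\to H^1(C)$ to be the canonical isomorphism if $H^2(C)=0$, and zero otherwise. Over a reduced ring we apply this to each factor of the total ring of fractions.

Suppose $C=[A^{d+1}\xrightarrow{M}A^d]$ in degrees $1,2$. By Cramer's rule, $\Pi(\det^{-1}C)$ is generated by the vector $b(M)\in\ker M$ of signed maximal minors of $M$.

Let $b_L$ be the image under $\Pi$ of a $\Lambda_L$-basis of $\det^{-1}C_L$. It lies in the torsion-free module $H_{L,\mathfrak p_0}$, and the following theorem is a statement in that module for $L=k$.

**Theorem 2.2.** *Let $c$ be an Euler system.*

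(i) *For every $R$, we have $c_k\in\Lambda_{\mathfrak p_0}b_k$.*

(ii) *If $R$ is a DVR, then $c_k\in\Lambda b_k$.*

Part (ii) implies Theorem B. Indeed, if $c_k=\lambda b_k$ is not torsion, then $b_k\ne0$, so $H^2$ is torsion and $H^1$ has rank one. The definition of $b_k$ then gives $\operatorname{char}(H^1/\Lambda c_k)=\lambda\operatorname{char}(H^2)$.

## 3. The generic matrix

Let $(A,\mathfrak m,\kappa)$ be a Noetherian local ring. Let $C=[A^{d+1}\xrightarrow{M_0}A^d]$, in degrees $1,2$, with $M_0\equiv0\bmod\mathfrak m$. Put $m=d(d+1)$ and, for $n\geq 2$,
$$A_n=A[x_1,\dots,x_m]/(\mathfrak m,x)^n .$$

A *deformation* of $C$ over $A_n$ is a perfect complex over $A_n$, together with a quasi-isomorphism between its reduction modulo $(x)$ and $C/\mathfrak m^n$. Over $\kappa[x]/(x)^2$ its differential has the form $\partial+\sum x_s\partial_s$. The $\partial_s$ induce *Bockstein maps*
$$\beta_s:H^1(C\otimes\kappa)\to H^2(C\otimes\kappa).$$
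Call the deformation *versal* if $\beta_1,\dots,\beta_m$ form a basis of the space of all $\kappa$-linear maps between these two spaces.

**Lemma 3.1.** *Let $c\in H^1(C)$. Suppose that for every $n$ the class $c\bmod\mathfrak m^n$ lifts to $H^1$ of some versal deformation over $A_n$. Then $c\in A\,b(M_0)$.*

*Proof.* We may assume $d\ge1$. Let $X$ be a $d\times(d+1)$ matrix of indeterminates, and put
$$\mathfrak n=(\mathfrak m,X),\qquad D=A[X]_{\mathfrak n},\qquad M=M_0+X.$$

We first show that $\ker M=D\,b(M)$. If $My=0$, then $b(M)\wedge y=0$ by Cramer's rule. So $y$ is a $1$-cocycle in the Koszul complex of the maximal minors of $M$. These minors generate an ideal of grade $2$ [BV, Thm. 2.5], so the first Koszul cohomology vanishes. Hence $y\in D\,b(M)$.

Now take a versal deformation over $A_n$ to which $c$ lifts. Its minimal model is a $d\times(d+1)$ matrix $M_n$, and we can choose bases so that $M_n\equiv M_0\bmod(x)$. By versality, the $A$-algebra map
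$$D/\mathfrak n^n\to A_n,\qquad X\mapsto M_n-M_0,$$
is surjective. Both rings have the same finite length, so it is an isomorphism. The lift of $c$ therefore gives $y\in D^{d+1}$ with $My\in\mathfrak n^nD^d$ and $y|_{X=0}\equiv c\bmod\mathfrak m^n$.

By the Artin–Rees lemma there is an $e$, independent of $n$, such that $y\in\ker M+\mathfrak n^{n-e}D^{d+1}$. Setting $X=0$ gives $c\in A\,b(M_0)+\mathfrak m^{n-e}A^{d+1}$ for all large $n$. Krull's intersection theorem finishes the proof. ∎

## 4. Tame twists are versal

Enlarge $S$ so that $\mathcal O_{k,S}$ has trivial class group. Put
$$\Omega_n=k\bigl(\mu_{p^n},(\mathcal O_{k,S}^\times)^{1/p^n}\bigr)\subset k_S,$$
and let $\mathcal P_n$ be the set of primes outside $S$ that split completely in $\Omega_n$.

For $q\in\mathcal P_n$, the $S$-ray class group modulo $q$ is $(\mathcal O_k/q)^\times/\mathcal O_{k,S}^\times$. It is cyclic of order divisible by $p^n$. So there is a surjection
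$$\psi_q:G_{S\cup\{q\}}\to\mathbb Z/p^n$$
that is totally ramified at $q$ and trivial on $G_v$ for all $v\in S$.

For a finite set $Q\subset\mathcal P_n$, these characters cut out an admissible field $L(Q)$, and
$$\Lambda_{L(Q)}=\Lambda[[x_q:q\in Q]]\big/\bigl((1+x_q)^{p^n}-1\bigr)_{q\in Q}.$$
Here the image of $g$ in $\Delta_{L(Q)}$ corresponds to $\prod_q(1+x_q)^{\psi_q(g)}$.

Let $\kappa$ be the residue field of a height one prime $\mathfrak p$ of $\Lambda$, in one of two cases.

- **Case $p$:** $\mathfrak p=\mathfrak p_0$, so $\kappa\cong\mathbb F((t))$.
- **Case $0$:** $R$ is a DVR and $\Lambda/\mathfrak p=R$, so $\kappa=R[1/p]$.

In both cases $\kappa$ is a local field, and $V=T_\kappa$ and $V'=\operatorname{Hom}(V,\kappa(1))$ are absolutely irreducible. Assume that
$$H^0(G_v,V/V_v^+)=H^0\bigl(G_v,(V_v^+)^*(1)\bigr)=0\quad\text{for all }v\mid p.\tag{4.1}$$
This is automatic in Case $p$.

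Let $Y=H^1(C_\emptyset(\kappa))$. Let $Y'$ be $H^1$ of the Selmer complex of $V'$ with the orthogonal local conditions. By (4.1), $Y\subset H^1(G_S,V)$ and $Y'\subset H^1(G_S,V')$. By Poitou–Tate duality [Ne, §§6.3, 7.6], cup product identifies $Y'$ with the dual of $H^2(C_\emptyset(\kappa))$.

Choose cocycles $a_i$ and $a'_j$ representing bases of $Y$ and $Y'$. Let $\ell_j$ be the linear form on $H^2(C_\emptyset(\kappa))$ given by $a'_j$.

By orthogonality, the class of $a_i\cup a'_j$ in $H^2(G_S,\kappa(1))$ is locally trivial at $S$. It is therefore zero, since the $S$-class group is trivial. Choose continuous $1$-cochains $z_{ij}$ on $G_S$ with $dz_{ij}=a_i\cup a'_j$.

Fix a generator of $\mathbb Z_p(1)$. For $g\in G_S$ with $g-1$ invertible on $V'$, define a matrix $\Theta(g)$ over $\kappa$ by
$$\Theta_{ij}(g)=z_{ij}(g)+\bigl\langle a_i(g),\,g(g-1)^{-1}a'_j(g)\bigr\rangle .$$
It depends continuously on $g$.

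### The Bockstein maps

Let $Q\subset\mathcal P_n$ be finite, with $\mathrm{Fr}_q-1$ invertible on $V'$ for each $q\in Q$. Put $u_{j,q}=(\mathrm{Fr}_q-1)^{-1}a'_j(\mathrm{Fr}_q)$, so that $a'_j|_{G_q}=du_{j,q}$.

In Case $p$, put $B=\kappa$. In Case $0$, put $B=R/p^n$, and suppose that the $a_i$ and $a_j'$ (with their local components), the $z_{ij}$ and the $u_{j,q}$ are all integral. In both cases $p^nB=0$. So $C_{L(Q)}$ defines Bockstein maps $\beta_q:H^1(C_Q(B))\to H^2(C_Q(B))$.

**Lemma 4.1.** *There are linear forms $\ell_j^Q:H^2(C_Q(B))\to B$ with $\ell_j^Q\circ\iota=\ell_j$ such that, after rescaling each $\psi_q$ by a unit,*
$$\ell_j^Q(\beta_q\iota a_i)=\Theta_{ij}(\mathrm{Fr}_q)\quad\text{in }B.$$

*Proof.* Together with the $u_{j,q}$, the cocycle $a'_j$ defines a cocycle of the dual Selmer complex with the strict local condition at $Q$. Let $\ell_j^Q$ be cup product with this cocycle, followed by the trace $H^3_c(G_{S\cup Q},B(1))\to B$.

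Inflation identifies the Selmer complexes for $S$ with those for $S\cup Q$ having unramified conditions at $Q$. The pairing is functorial in the local conditions. Hence $\ell_j^Q\circ\iota=\ell_j$.

The coefficient of $x_q$ in the differential is $-\psi_q\cup(\cdot)$ on global cochains. It is zero on the local terms, because $\psi_q|_{G_v}=0$ for $v\in S$. So $\beta_q\iota a_i$ is represented by $-\psi_q\cup a_i$, with zero local components.

Its cup product with the dual cocycle has global component
$$-\psi_q\cup a_i\cup a'_j=d(\psi_q\cup z_{ij}).$$
Its local component is $0$ at $v\in S$, and is $\pm\psi_q\cup a_i\cup u_{j,q'}$ at $q'\in Q$. Subtracting the coboundary of $\psi_q\cup z_{ij}$, we obtain, with a universal sign,
$$\ell_j^Q(\beta_q\iota a_i)=\pm\sum_{q'\in Q}\operatorname{inv}_{q'}(\psi_q\cup\xi_{q'}),\qquad \xi_{q'}=z_{ij}+a_i\cup u_{j,q'}.$$

Each $\xi_{q'}$ is an unramified cocycle of $G_{q'}$ with values in $B(1)$, and $\xi_{q'}(\mathrm{Fr}_{q'})=\Theta_{ij}(\mathrm{Fr}_{q'})$. For $q'\ne q$ both factors are unramified, so the term vanishes. The character $\psi_q$ is totally ramified at $q$. By local reciprocity, the remaining term is therefore $\xi_q(\mathrm{Fr}_q)$ times a unit of $\mathbb Z/p^n$ that depends only on $\psi_q$. ∎

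### The spanning property

**Lemma 4.2.** *Let $H\subset G_S$ be a closed normal subgroup acting trivially on $\kappa(1)$. Suppose that $\tau\in H$ acts on $V$ by a scalar $\zeta$ with $\zeta^2\ne1$. Let $N$ be the kernel of $H\to GL(V)$. Then the matrices $\Theta(g)$, for $g\in N\tau$, span the space of all matrices over $\kappa$.*

*Proof.* The image of $\tau$ in $G_S/N$ is central. It acts on $V$ by $\zeta$ and on $V'$ by $\zeta^{-1}$. It follows that $V\not\cong V'$ and that
$$H^1(G_S/N,V)=H^1(G_S/N,V')=0 .$$

Consider the $G_S$-equivariant homomorphism
$$N\to V^{\dim Y}\oplus V'^{\,\dim Y'},\qquad g\mapsto\bigl((a_i(g))_i,(a'_j(g))_j\bigr).$$
Its image spans the target. Otherwise, by semisimplicity and Schur's lemma, a nontrivial linear combination of the $a_i$, or of the $a'_j$, would vanish on $N$. That combination would be a coboundary, contrary to the choice of bases.

Let $g,h\in N$ and $\gamma=ghg^{-1}h^{-1}$. Then $a_i(\gamma)=0$ and $a'_j(\gamma)=0$. The identity $dz_{ij}=a_i\cup a_j'$ reads
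$$z_{ij}(g_1g_2)=z_{ij}(g_1)+z_{ij}(g_2)-\langle a_i(g_1),g_1a'_j(g_2)\rangle\qquad(g_1,g_2\in H).$$
Apply it to the product $\gamma\tau$ and to $gh=\gamma\cdot hg$. This gives
$$\Theta_{ij}(\gamma\tau)-\Theta_{ij}(\tau)=z_{ij}(\gamma)=\langle a_i(h),a'_j(g)\rangle-\langle a_i(g),a'_j(h)\rangle .$$

The right side is a $\kappa$-bilinear, matrix-valued function of the images of $g$ and $h$ in $V^{\dim Y}\oplus V'^{\,\dim Y'}$. On the whole space this function takes every elementary matrix as a value. Since the image of $N$ spans that space, its values on the image of $N$ span all matrices. ∎

**Proof of Theorem 2.2(i).** Put $A=\Lambda_{\mathfrak p_0}$ and fix $n\ge2$. Let $H=\operatorname{Gal}(k_S/\Omega_n)$. Choose $\tau\in H$ acting trivially on $\bar T$ and with nontrivial image in $\Gamma$. It acts on $V$ by a scalar of infinite order.

By Lemma 4.2, continuity and the Chebotarev theorem, there is a finite set $Q\subset\mathcal P_n$ such that the $\Theta(\mathrm{Fr}_q)$, for $q\in Q$, form a basis of the space of matrices. Put $L=L(Q)$.

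Since $p\in\mathfrak m$ and $(1+x)^{p^n}-1\in(p,x)^{n}$, the ring $A_n$ of §3 is a quotient of $A[\Delta_L]$. By Lemma 2.1(c), $C_L\otimes^{\mathbf L}A_n$ is a deformation of $C_{k,\mathfrak p_0}$. It is versal by Lemma 4.1, and $E_L^{-1}c_L$ lifts $c_k$. As $n$ is arbitrary, Lemma 3.1 applies. ∎

## 5. Primes of characteristic zero

**Proposition 5.1.** *Let $R$ be a DVR, and suppose that:*

($\alpha$) *some $\tau\in G_k$ fixing all $p$-power roots of all elements of $k$ acts on $T$ by a scalar $\zeta$ with $\zeta^2\neq1$;*

($\beta$) *for each $v\mid p$, some element of $G_v$ fixing $\mu_{p^\infty}$ has no eigenvalue $1$ on $T$.*

*Then $c_k\in\Lambda[1/p]\,b_k$ for every Euler system $c$.*

*Proof.* It suffices to show that $c_k\in\Lambda_{\mathfrak p}b_k$ for every height one prime $\mathfrak p\not\ni p$. After enlarging $R$ and $S$ we are in Case $0$ of §4. Condition (4.1) follows from ($\beta$). Put $A=\Lambda_{\mathfrak p}$. By ($\alpha$) we have $H^0(G_k,V)=0$, so $C_{k,\mathfrak p}$ has amplitude $[1,2]$.

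*Choice of primes.* Apply Lemma 4.2 with $H=\operatorname{Gal}(k_S/\bigcup_n\Omega_n)$. We get $g_1,\dots,g_m\in N\tau$ such that the $\Theta(g_s)$ form a basis of the space of matrices. Each $g_s$ acts on $T_\Lambda(-1)$ by $\zeta$.

By Chebotarev, choose sets $Q_n=\{q_{1,n},\dots,q_{m,n}\}\subset\mathcal P_n$ of $m$ primes with $\mathrm{Fr}_{q_{s,n}}\to g_s$ in $G_S$. For large $n$, the operators $(\mathrm{Fr}_{q_{s,n}}-1)^{-1}$ on $V'$ exist and are bounded. So, after multiplying the $a_i$, $a_j'$ and $z_{ij}$ by fixed powers of $p$, Lemma 4.1 applies to $Q_n$ for all large $n$.

Put $L_n=L(Q_n)$. Then $E_{L_n}$ converges to $E_\infty=(1-\zeta)^{m\operatorname{rk}T}$, which is a unit of $A$.

*Patching.* Represent $C_k$ and $C_{L_n}$ by minimal free complexes $P$ and $P_n$, in degrees $0,1,2$. Represent $c_k$ by a cocycle $\tilde c\in P^1$. The ranks of $P_n$ are bounded by Lemma 2.1(c), so we may pass to a subsequence on which they are constant. Choose bases, and choose:

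- a chain map $\iota_n:P\to P_n/(x)$ representing $\iota$;
- a null-homotopy of $E_{L_n}$ on the cone of $\iota_n$;
- a cocycle $\tilde c_n\in P_n^1$ representing $c_{L_n}$;
- an element of $P_n^0/(x)$ whose coboundary is $\tilde c_n-E_{L_n}\iota_n\tilde c$.

Lift the entries of all these data, and of the differentials, to the compact ring $\Lambda[[x_1,\dots,x_m]]$. Pass to a subsequence on which they converge.

The elements $(1+x_s)^{p^n}-1$ tend to $0$. So in the limit we obtain a free complex $P_\infty$ over $\Lambda[[x]]$, a chain map $\iota_\infty:P\to P_\infty/(x)$ and a cocycle $\tilde c_\infty$. The element $E_\infty$ is null-homotopic on the cone of $\iota_\infty$. Hence $\iota_\infty$ is a quasi-isomorphism over $A$. Thus $P_\infty$ gives a deformation of $C_{k,\mathfrak p}$ over every $A_n$, and $E_\infty^{-1}\tilde c_\infty$ lifts $c_k$.

*Versality.* Work modulo $\mathfrak p$, and represent $a_i$ by a cocycle in $P^1/\mathfrak p$. Write the differential of $P_\infty$ modulo $(x)^2$ as $\partial+\sum x_s\partial_s$. Since $\iota_\infty$ is a quasi-isomorphism over $\kappa$, there are $e\geq 0$ and integral elements $y,y'$ with
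$$p^e\,\partial_s\iota_\infty a_i=\iota_\infty y+\partial y'.$$

Fix $t$. For large $n$ the same identity holds modulo $p^t$ for $P_n$ and $\iota_n$. Applying $\ell_j^{Q_n}$ and Lemma 4.1 gives
$$\ell_j(y)\equiv p^e\,\Theta_{ij}(\mathrm{Fr}_{q_{s,n}})\pmod{p^t}.$$
Letting $n$ and then $t$ tend to infinity, we find $\ell_j(\beta_sa_i)=p^{-e}\ell_j(y)=\Theta_{ij}(g_s)$. So the deformations are versal, and Lemma 3.1 applies. ∎

## 6. Recovering $T$ from its twists

**Lemma 6.1.** *Let $F/\mathbb Q$ be a finite Galois extension containing $k$, and let $g_0\in G_{\mathbb Q(\mu_{p^\infty})}$. There is an $e$ such that, for every $n$, infinitely many primes $q\equiv1\bmod p^n$ have the following two properties.*

1. *The Frobenius class of $q$ in $F$ is that of $g_0$.*
2. *Let $L/k$ be the subextension of $k(\mu_q)/k$ of degree $p^n$. Then the decomposition group in $L/k$ of each $v\mid p$ has index at most $p^e$.*

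*Proof.* The extension $\mathbb Q(\mu_{p^\infty},p^{1/p^\infty})/\mathbb Q(\mu_{p^\infty})$ is infinite. So some $g\in g_0G_{F(\mu_{p^\infty})}$ moves $p^{1/p^t}$, for some $t$.

Take $q$ unramified, with Frobenius $g$, in $F(\mu_{p^{n+t}},p^{1/p^t})$. Then $p$ is not a $p^t$-th power modulo $q$. So $\mathrm{Fr}_p$ generates a subgroup of index less than $p^t$ in the $p$-part of $(\mathbb Z/q)^\times$. Finally $\mathrm{Fr}_v=\mathrm{Fr}_p^{f}$ for some $f\le[k:\mathbb Q]$. ∎

These extensions $L/k$ are cyclic, totally ramified at the primes above $q$, and unramified elsewhere.

**Proof of Theorem 2.2(ii).** Let $\pi$ be a uniformiser of $R$. Then $A=\Lambda_{\mathfrak p_0}$ is a DVR with uniformiser $\pi$. By part (i), $c_k=\lambda b_k$ with $\lambda\in A$. We may assume $b_k\ne0$, and we must show that $\lambda\in\Lambda$.

Take $L$ of degree $p^n$ from Lemma 6.1, with $F$ the Galois closure of $k$, $g_0=1$, and $q$ not below $S$. Write $\Delta=\Delta_L$. Part (i), applied over $R[\Delta]$, gives
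$$c_L=\lambda_Lb_L,\qquad \lambda_L\in A[\Delta]=A[x]/\bigl((1+x)^{p^n}-1\bigr).$$
By Lemma 2.1(c) we can normalise $b_L$ so that it specialises to $E_Lb_k$ at $x=0$. Then $\lambda_L(0)=\lambda$.

For a character $\psi$ of $\Delta$, let $R_\psi$ be the ring of integers of the field generated by $R$ and the values of $\psi$. Put $\Lambda_\psi=R_\psi[[\Gamma]]$ and $T_\psi=T\otimes R_\psi(\psi^{-1})$.

*Step 1. There is an $n_0\geq 1$, independent of $n$, such that $T_\psi$ satisfies ($\alpha$) and ($\beta$) whenever $\psi$ has order at least $p^{n_0}$.*

Fix $g\in G_k$ whose $p$-adic cyclotomic character is an integer $r>1$. Let $\sigma$ be an element of an inertia group above $q$ that maps to a generator of $\Delta$. Put
$$\tau=g\sigma g^{-1}\sigma^{-r}.$$
Both $\sigma$ and $\tau$ act trivially on $T$ and on $\mu_{p^\infty}$. Conjugation by $g$ raises Kummer characters to the power $r$, so $\tau$ fixes all $p$-power roots of elements of $k$. It acts on $T_\psi$ by the scalar $\psi(\sigma)^{r-1}$. So ($\alpha$) holds once the order of $\psi$ does not divide $2(r-1)$.

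For $v\mid p$, fix $\phi_v\in G_v$ that is trivial on $\mu_{p^\infty}$ and lifts a positive power of Frobenius. This is possible because $k_v(\mu_{p^\infty})$ has finite residue field. The image of $\phi_v$ generates a subgroup of bounded index in $\Delta$. If $\psi$ has large order, then so does $\psi(\phi_v)$, which is then not an eigenvalue of $\phi_v$ on $T$. This gives ($\beta$).

*Step 2. Most twists of $\lambda_L$ have no poles.*

Let $\psi$ have order at least $p^{n_0}$. By Lemma 2.1(b), the $\psi$-specialisation of $C_L$ agrees with the Selmer complex of $T_\psi$ after inverting $p$. So Proposition 5.1 gives
$$\psi(\lambda_L)\in\Lambda_\psi[1/p]\qquad\text{whenever }\psi(b_L)\neq0.\tag{6.1}$$

The Galois orbits of characters $\psi$ correspond to the monic irreducible factors of $(1+x)^{p^n}-1$ over $R$. Each factor has constant term divisible by $\pi$.

We now bound the number of orbits with $\psi(b_L)=0$. Let $M_0$ be a minimal matrix for $C_{k,\mathfrak p_0}$. Since $b_k\ne0$, it has a nonzero maximal minor, of valuation $\mu$ say. The complex $C_{L,\mathfrak p_0}$ has a minimal matrix $M_L$ lifting $M_0$, and $b_L$ is a unit multiple of $b(M_L)$. Let $f\in A[x]$ represent the corresponding minor of $M_L$, so that $f(0)$ has valuation $\mu$.

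If $\psi(b_L)=0$, the factor belonging to $\psi$ divides $f$. The product of all such factors is monic, so it divides $f$ in $A[x]$. Evaluating at $0$ shows that there are at most $\mu$ of them.

*Step 3. Conclusion.*

Let $h\in R[x]$ be the product of the factors belonging to those $\psi$ of order at least $p^{n_0}$ with $\psi(b_L)\ne0$. By Step 2, $\pi^{n-n_0-\mu}$ divides $h(0)$.

By (6.1), the image of $\lambda_L$ in $A[x]/(h)$ lies in $\Lambda[1/p][x]/(h)=\prod_\psi\Lambda_\psi[1/p]$, where the product is over these orbits. Hence the remainder of $\lambda_L$ on division by $h$ has coefficients in $A\cap\Lambda[1/p]=\Lambda$. Setting $x=0$ gives
$$\lambda\in\Lambda+\pi^{n-n_0-\mu}A .$$

This holds for every large $n$. The ring $\Lambda$ is $\pi$-adically complete, and $\Lambda\cap\pi^tA=\pi^t\Lambda$ for all $t$. So $\Lambda$ is closed in $A$, and $\lambda\in\Lambda$. ∎

**Proof of Corollary C.** All stable lattices are homothetic, so we may take Kato's lattice $T=V_{O_\lambda}(f)$. Its reduction is odd and irreducible, hence absolutely irreducible since $p$ is odd.

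Decompose Kato's Iwasawa algebra according to the characters of $\operatorname{Gal}(\mathbb Q(\mu_p)/\mathbb Q)$. Each of the corresponding twists of $T$ satisfies (irr) and (rk), with $T_p^+$ the whole module.

By [Ka2, Thm. 12.4], $\mathbf H^1(T)_{\mathfrak p}$ is free of rank one. By [Ka2, Thm. 12.6 and Ex. 13.3], a submodule of finite index in $Z(f,T)$ is generated by bottom classes of Euler systems for $T$. One of these classes therefore generates $Z(f,T)_{\mathfrak p}$. Apply Theorem B to its Euler system. ∎

## 7. Proof of Theorem A

Now let $k\subset\mathbb C$ be imaginary quadratic, and view its abelian extensions inside $\mathbb C$. Let $K/k$ be finite abelian with group $G$. Let $S$ contain $\infty$ and the ramified primes, with $|S|\ge2$.

Let $D_{K,S}$ be the Weil-étale complex of $\mathbb G_m$ over $\mathcal O_{K,S}$ [BKS, §2]. It is a perfect complex of $\mathbb Z[G]$-modules with $H^0=\mathcal O_{K,S}^\times$. Its $H^1$ is an extension of $X_{K,S}$, the group of divisors of degree zero supported above $S$, by the $S$-class group of $K$.

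The Dirichlet regulator identifies $\mathbb R\otimes\det D_{K,S}$ with $\mathbb R[G]$. Let $\mathfrak z_{K,S}$ be the element corresponding to $\sum_\chi L_S^*(\chi^{-1},0)e_\chi$. The eTNC asserts that *$\mathfrak z_{K,S}$ is a $\mathbb Z[G]$-basis of $\det D_{K,S}$* [BKS, §3].

It suffices to prove this over $\mathbb Z_p[G]$, for every $p$ and every isomorphism $\mathbb C\cong\mathbb C_p$. Fix these, and write $\mathfrak z_{K,S}$ as $\nu_K$ times a $\mathbb Z_p[G]$-basis, with $\nu_K\in\mathbb C_p[G]^\times$. We must show that $\nu_K\in\mathbb Z_p[G]^\times$.

We use four known facts.

**(E1) Functoriality** [BF2, Bu]. The class of $\nu_K$ modulo $\mathbb Z_p[G]^\times$ is independent of $S$. The complexes and zeta elements are compatible with passage to quotients of $G$. Restriction to the trivial subgroup and the analytic class number formula give $\prod_\chi\chi(\nu_K)\in\mathbb Z_p^\times$.

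**(E2) The absolutely abelian case** [BG, Fl]. If $K/\mathbb Q$ is abelian, then $\nu_K\in\mathbb Z_p[G]^\times$.

**(E3) Stark elements** [BF1; BKS, §§2, 5]. The infinite places give a free quotient $\mathbb Z[G]$ of $X_{K,S}$. Let $D^\circ_{K,S}$ be the fibre of $D_{K,S}\to\mathbb Z[G][-1]$, shifted into degrees $1,2$. Then $\det^{-1}D^\circ_{K,S}=\det D_{K,S}$, and $\varepsilon_{K,S}=\Pi(\mathfrak z_{K,S})$ is the rank one Stark element. For $K\subset K'$ and $S\subset S'$,
$$N_{K'/K}\,\varepsilon_{K',S'}=\prod_{q\in S'\setminus S}(1-\mathrm{Fr}_q^{-1})\,\varepsilon_{K,S}.$$
If $S$ contains the primes above $p$, then $\mathbb Z_p\otimes D^\circ_{K,S}\simeq R\Gamma(\mathcal O_{K,S},\mathbb Z_p(1))$, compatibly with change of $K$.

**(E4) Integrality** [St; Ta, Ch. IV, §3; BKS, §2]. Let $w\notin S$ be a prime not dividing $6$, and put $\delta_w=1-Nw\cdot\mathrm{Fr}_w^{-1}$. The group $U_{K,S,w}$ of $S$-units of $K$ congruent to $1$ modulo $w$ is torsion-free. By the theory of elliptic units, $\delta_w\varepsilon_{K,S}\in U_{K,S,w}$.

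The $w$-modification of $D^\circ_{K,S}$ has amplitude $[1,2]$, first cohomology $U_{K,S,w}$, and inverse determinant $\delta_w\det D_{K,S}$. So Cramer's rule also gives
$$\delta_w\nu_K^{-1}\varepsilon_{K,S}\in\mathbb Z_p\otimes U_{K,S,w}.$$

By (E1) and compactness we can choose the $\nu_K$ compatibly for all $K$. They then define a function $\nu(\chi)$ on the characters of $G_k$ of finite order. Below we take $w\nmid 6p$.

### Step 1. Integrality in cyclotomic towers

Let $S$ contain the primes above $p$. Write $\mathcal G=\operatorname{Gal}(Kk_\infty/k)=G_0\times\Gamma$ with $G_0$ finite, and put $\mathbb I=\mathbb Z_p[[\mathcal G]]$. Let $\mathcal C$ be the Iwasawa cohomology complex of $\mathbb Z_p(1)$ over the $S$-integers of $Kk_\infty$.

The elements $\nu^{-1}\mathfrak z_{Kk_n,S}$ form a basis of $\det^{-1}\mathcal C$. Let $b$ be its image under $\Pi$. Put
$$\varepsilon=\delta_w^{-1}(\delta_w\varepsilon_{Kk_n,S})_n\in H^1(\mathcal C)\otimes\operatorname{Frac}\mathbb I .$$
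This does not depend on $w$.

Call a finite order character $\chi$ of $\mathcal G$ *generic* if it is nontrivial on $G_v$ for every finite $v\in S$. All but finitely many characters are generic. At a generic $\chi$, the rational specialisation of $\mathcal C$ has cohomology only in degree $1$, of dimension one. Hence $\varepsilon=\lambda b$ for a unique $\lambda\in\operatorname{Frac}\mathbb I$, and
$$\chi(\lambda)=\nu(\chi)\quad\text{for all generic }\chi.\tag{7.1}$$

We claim that $\lambda\in\mathbb I$. Since $\mathbb I$ is free over $\mathbb Z_p[[\Gamma]]$, it suffices to check this at the height one primes above $p$ and after inverting $p$.

*Primes above $p$.* Let $R$ be a local factor of $\mathbb Z_p[G_0]$, and let $T$ be $R(1)$ twisted by the inverse of the tautological character. Take $T_v^+=T$. Then (irr) is clear, and the core rank is $2-1=1$.

By (E3) and (E4), the classes $(\delta_w\varepsilon_{Kk_nL,S\cup Q_L})_n$ form an Euler system for $T$ and the set $S\cup\{w\}$. Its bottom class is $\delta_w\varepsilon$. The element $\delta_w$ is a unit at $\mathfrak p_0$. So Theorem 2.2(i) and Lemma 2.1(b) show that $\lambda$ is integral at $\mathfrak p_0$.

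*After inverting $p$.* Let $\chi$ be a character of $G_0$, and let $\lambda_\chi\in\operatorname{Frac}\mathbb Z_p[\chi][[\Gamma]]$ be the image of $\lambda$. By (7.1), $\lambda_\chi$ is determined by the function $\nu$. We may therefore compute it with $K$ the field cut out by $\chi$, and with $S$ consisting only of $\infty$, the primes above $p$ and the primes ramified in $K$.

Then $T=\mathbb Z_p[\chi](1)\otimes\chi^{-1}$ has $T^{I_v}=0$ at every finite $v\in S$ with $v\nmid p$. By Theorem 2.2(ii) and Lemma 2.1(b), $\delta_w\lambda_\chi\in\mathbb Z_p[\chi][[\Gamma]][1/p]$ for almost all $w$.

Suppose that $\lambda_\chi$ has a pole at a continuous character $\eta$ of $\Gamma$. Then $\chi\eta(\mathrm{Fr}_w)=Nw$ for almost all $w$, so $\chi\eta$ is the cyclotomic character. Hence $Kk_\infty\subset k(\mu_{p^\infty})$ is abelian over $\mathbb Q$. But then (E2) and (7.1) show that $\lambda_\chi$ is integral, a contradiction. This proves the claim.

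By (7.1), the elements $\lambda\in\mathbb I$ are compatible as $K$ and $S$ vary. They define $\lambda\in\mathbb Z_p[[G_k^{\rm ab}]]$, and $\lambda(\chi)=\nu(\chi)$ in each of the following cases:

- $\chi$ is nontrivial on $G_v$ for all $v\mid p$. Use (7.1) for the field cut out by $\chi$ and the smallest $S$.
- $\chi$ is trivial on $G_{k(\mu_{p^\infty})}$. By (E2), $\nu$ is given on that tower by an element of the Iwasawa algebra, and this element equals $\lambda$ by (7.1).

### Step 2. Trivial zeros

We show that $\lambda(\chi)=\nu(\chi)$ for the remaining characters. So let $\chi$ be nontrivial on $G_{k(\mu_{p^\infty})}$, and let $K$ be the field it cuts out, with group $G$.

Let $S$ consist of $\infty$, the ramified primes, and one further prime that does not split completely in $K$. Then $L_S(\chi^{-1},s)$ has a simple zero at $s=0$, so $e_\chi\varepsilon_{K,S}\ne0$. Fix $w$. For $K'\supset K$ and $S'\supset S$ with $w\notin S'$, put
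$$y_{K',S'}=\delta_w(1-\lambda\nu^{-1})\,\varepsilon_{K',S'}.$$
This lies in $\mathbb Z_p\otimes U_{K',S',w}$, by (E4) and Step 1.

Let $\chi^c$ be the conjugate of $\chi$ under $\operatorname{Gal}(k/\mathbb Q)$. A group is not the union of two proper subgroups, so there is $g_0\in G_{k(\mu_{p^\infty})}$ with $\chi(g_0)\ne1$ and $\chi^c(g_0)\ne1$.

Apply Lemma 6.1 to $g_0$ and the Galois closure of $K$ over $\mathbb Q$, with $q$ not below $S\cup\{w\}$. We obtain $L/k$ with cyclic group $\Delta$ of order $p^n$. Put $S'=S\cup Q_L$. The element
$$E=\prod_{\mathfrak q\mid q}(1-\mathrm{Fr}_{\mathfrak q}^{-1})\in\mathbb Z[G]$$
is independent of $n$, and $\chi(E)\neq0$.

Fix $n_1$ with $p^{n_1}\ge p^e|G|$, where $e$ comes from Lemma 6.1. Let $\psi$ be a character of $\Delta$ of order greater than $p^{n_1}$. Its restriction to each $G_v$ with $v\mid p$ has order greater than $|G|$. So $\chi'\psi$ is nontrivial on these groups for every character $\chi'$ of $G$. By Step 1, the $\chi'\psi$-component of $y_{KL,S'}$ vanishes.

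It follows that $y_{KL,S'}$ is fixed by the subgroup of $\Delta$ of order $p^{n-n_1}$. Therefore
$$E\,y_{K,S}=N_{KL/K}\,y_{KL,S'}\in p^{n-n_1}\bigl(\mathbb Z_p\otimes U_{KL,S',w}\bigr).$$

The group $U_{KL,S',w}$ is torsion-free, so an element of it with a nonzero power in $U_{K,S,w}$ is a $\Delta$-invariant $S$-unit. Thus $U_{KL,S',w}/U_{K,S,w}$ is torsion-free. Hence $Ey_{K,S}$ is divisible by $p^{n-n_1}$ in $\mathbb Z_p\otimes U_{K,S,w}$ for all large $n$, and so it is zero.

The quantities $\chi(E)$, $\chi(\delta_w)$ and $e_\chi\varepsilon_{K,S}$ are nonzero. We conclude that $\lambda(\chi)=\nu(\chi)$.

### Step 3. The class number formula

For every $K$, the element $\nu_K$ is now the image of $\lambda$, so it lies in $\mathbb Z_p[G]$. By (E1), the product of the integral numbers $\chi(\nu_K)$ is a unit. So each of them is a unit, and $\nu_K\in\mathbb Z_p[G]^\times$. This proves Theorem A. ∎

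### Annihilators

Let $K/k$, $S$ and $w\nmid6$ be as in (E4), and let $\mathcal S$ be $H^2$ of the $w$-modification of $D^\circ_{K,S}$. There is an exact sequence
$$0\to\operatorname{Cl}_S^w(K)\to\mathcal S\to X_{K,S\setminus\{\infty\}}\to0,$$
where $\operatorname{Cl}_S^w(K)$ is the $S$-ray class group of $K$ modulo $w$. As in [BKS, §7], Theorem A gives the following.

**Corollary 7.1.** *For every finite abelian extension $K$ of an imaginary quadratic field,*
$$\bigl\{\varphi(\delta_w\varepsilon_{K,S}):\varphi\in\operatorname{Hom}_{\mathbb Z[G]}(U_{K,S,w},\mathbb Z[G])\bigr\}=\operatorname{Fitt}_{\mathbb Z[G]}(\mathcal S).$$
*In particular, this ideal annihilates $\operatorname{Cl}_S^w(K)$.*

*Proof.* Over $\mathbb Z_p[G]$ the modified complex is a $d\times(d+1)$ matrix $M$ with cokernel $\mathbb Z_p\otimes\mathcal S$. By Theorem A, $\delta_w\varepsilon_{K,S}$ is a unit multiple of $b(M)$. The image of $M$ is $\mathbb Z_p$-free, so every homomorphism $\ker M\to\mathbb Z_p[G]$ extends to $\mathbb Z_p[G]^{d+1}$. The values of these homomorphisms on $b(M)$ therefore form the ideal of maximal minors of $M$, which is the Fitting ideal. ∎
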